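# Intersecting D6-branes and a G₂ metric with a finite circle at infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Metrics with holonomy $G_2$ are constructed that have a conical singularity and a Killing field of bounded length. The link of the singularity is the weighted projective space $\mathbb{WCP}^3_{p,p,q,q}$. At infinity, the circle quotient is asymptotic to flat $\mathbb C^3$, and the fixed points approach two transverse special Lagrangian planes. These metrics lift intersecting stacks of $p$ and $q$ D6-branes to M-theory at finite string coupling. They are obtained for an open set of intersection angles, provided $q/p$ is small.

**Contents.** 1. Introduction · 2. Preliminaries · 3. A Hessian equation · 4. A pair of closed forms · 5. Three-forms on the model spaces · 6. The linearized problem · 7. Removing the torsion

## 1. Introduction

Fix coprime positive integers $p,q$, and let $\mathscr C$ be the quotient of $(\mathbb C^2\times\mathbb C^2)\setminus0$ by the circle acting with weights $(q,-p)$. This orbifold is $\mathbb R^+\times\mathbb{WCP}^3_{p,p,q,q}$. It retains a circle action, and two Hopf maps identify the orbit space with $\mathscr M=\mathbb R^6\setminus0$. In coordinates $(\mathbf u,\mathbf v)\in\mathbb R^3\times\mathbb R^3$, the fixed points lie over the planes $\mathbf u=0$ and $\mathbf v=0$.

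Atiyah and Witten [AtW] argued that M-theory on $\mathscr C$ describes $p$ and $q$ D6-branes on two special Lagrangian planes in $\mathbb C^3$; see also [AcW]. For $p=q=1$, Acharya, Bryant and Salamon [ABS] computed the quotient of the conical $G_2$ metric of [BS]. The planes are indeed Lagrangian, but the quotient is not even complex. They observed that the orbits on a cone grow without bound, so that no collapse to a Calabi–Yau space can occur.

The duality therefore calls for a different metric $h$ on $\mathscr C$. It should be conical near the origin, while far away it should be a superposition of two Taub–NUT metrics over flat $\mathbb C^3$. Rescaling would then join the two sides of the duality:

$$(\mathscr C,\ \text{a }G_2\text{ cone})\ \xleftarrow{\ \ t\to\infty\ \ }\ (\mathscr C,\ t^2h)\ \xrightarrow{\ \ t\to0\ \ }\ (\mathbb C^3,\ \text{two special Lagrangian planes})$$

*Figure 1: The two limits of one metric*

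We prove that $h$ exists when $q/p$ is small and the three angles between the planes are close to $\pi/3$ (Theorem 2.2). To our knowledge, no such metric was previously known for any multiplicities or any transverse pair of planes. The method does not reach $p=q=1$.

Lifts of this kind have long been expected in physics [G, U]. Foscolo, Haskins and Nordström constructed $G_2$ metrics collapsing to Calabi–Yau 3-folds along free circle actions [FHN1]. They also found a cohomogeneity-one metric with a finite circle at infinity and a singularity modelled on the cone over $S^3\times S^3$ [FHN2, FHN3]. In their examples, no fixed points extend to infinity.

The closest construction is that of Zhou [Z]. It twists a circle action on a compact nearly Kähler or nearly parallel manifold, inserts Taub–NUT fibres, and inverts the linearized equation by estimating its adjoint. Our argument shares that outline. It also uses Joyce's device of approximating $(\varphi,*\varphi)$ by a pair of closed forms [J, JK]. The additional difficulties here are the singular point, at which the cone is itself unknown, and the two branes running out to infinity. The cones that appear are instances of those predicted in [AcW]. Such cones are announced in [Z] for $p/q$ close to $1$.

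**Glossary of notation**

| symbol | defined on | description |
|---|---|---|
| $\varphi_0,\psi_0$ | $\mathscr P=\text{Taub–NUT}\times\mathbb R^3$ | product $G_2$ structure |
| $\omega,\rho$ | $\mathscr M$ | its contractions with the Killing field |
| $g,\ \mathscr L$ | $\mathbb R^3\setminus0$ | potential and Jacobi operator of the second brane |
| $\varphi_\varepsilon,\psi_\varepsilon$ | $\mathscr C$ | approximate solution, where $\varepsilon=q/p$ |
| $r,\ s$ | $\mathscr C$ | radius and regularity scale |
| $h,\ h^c,\ h_\infty$ | $\mathscr C$ | the $G_2$ metric and its two asymptotic models |

We state the theorem in Section 2. The larger stack is represented exactly by $\mathscr P$, and in Section 3 we locate the smaller one by solving a scalar equation. Section 4 inserts it. Sections 5 and 6 establish a linear estimate that is uniform in $\varepsilon$ (Theorem 6.1), and the proof is completed in Section 7.

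## 2. Preliminaries

We refer to [B, J] for the following facts. A positive 3-form $\varphi$ determines a metric and a 4-form $\psi=\Theta(\varphi)=*\varphi$. It is torsion-free if both forms are closed. The derivative of $\Theta$ is
$$\Theta'=*(\tfrac43\pi_1+\pi_7-\pi_{27}),$$
and $\Lambda^3_{27}$ consists of the 3-forms $\alpha$ with $\alpha\wedge\varphi=0=\alpha\wedge\psi$. If $\varphi$ is closed, then $\pi_7\,d\psi=0$ and the scalar curvature is $-\frac12|d\psi|^2$.

Bold letters denote triples of forms. A dot product of triples includes the wedge product, and $*\mathbf e=(e_{23},e_{31},e_{12})$. Given a coframe $(\mathbf e,\theta,d\mathbf v)$ and a function $U>0$, the Gibbons–Hawking ansatz [GH] gives the dual pair
$$\begin{aligned}
\varphi[\mathbf e,\theta,\mathbf v,U]&=e_{123}+\mathbf e\cdot(\theta\wedge d\mathbf v-U{*d\mathbf v}),\\
\psi[\mathbf e,\theta,\mathbf v,U]&=*\mathbf e\cdot(\theta\wedge d\mathbf v-U{*d\mathbf v})-U\theta\wedge dv_{123},
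\end{aligned}\tag{2.1}$$
with metric $|\mathbf e|^2+U^{-1}\theta^2+U|d\mathbf v|^2$.

Let $\mathbf u,\mathbf v$ be the images of $(y_0,y_1)\in\mathbb C^2\times\mathbb C^2$ under the Hopf map. Their norms are $u=|y_0|^2$ and $v=|y_1|^2$. Put
$$R=u+v,\qquad r=(R+R^2)^{1/2}.$$
Let $\theta_0,\theta_1$ be the multiples of the Hopf connections for which $d\theta_0=*d(1/u)$ and $d\theta_1=*d(1/v)$. Let $X_0,X_1$ be the dual generators of the two circles. With $\varepsilon=q/p$, the form
$$\theta=\theta_0+\varepsilon\theta_1$$
annihilates $\varepsilon X_0-X_1$, so it passes to $\mathscr C$. There $X_0$ induces a vector field $X$ with $\theta(X)=1$.

**Lemma 2.1.** *Let $\mathbf n=v^{-1}\mathbf v\times d\mathbf v$, $\ \boldsymbol\kappa=-\mathbf v\theta_1-\mathbf n$ and $\Gamma=-\frac12v^2d\theta_1$. Then*
$$d\boldsymbol\kappa=\theta_1\wedge d\mathbf v-v^{-1}{*d\mathbf v},\qquad d\Gamma=v^{-1}dv_{123}.$$
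*The forms $\boldsymbol\kappa$, $\Gamma$ and $\theta_1\wedge\Gamma$ are smooth on $\mathbb C^2$.*

*Proof.* The first right-hand side is a constant hyperkähler triple on $\mathbb C^2$, and $\boldsymbol\kappa$ is half its contraction with the Euler field. The second formula is immediate. Both $\Gamma$ and $\theta_1\wedge\Gamma$ are polynomials in $v$, the smooth form $v\theta_1$, and their exterior derivatives. ∎

Let $\mathscr T$ be $\mathbb C^2$ with the Taub–NUT metric defined by $V=1+1/u$. The product $\mathscr P=\mathscr T\times\mathbb R^3$ has the torsion-free structure $\varphi_0=\varphi[d\mathbf x,\theta_0,\mathbf u,V]$, with dual form $\psi_0$. Its reduction in the sense of [AS] is described by the closed forms
$$\omega=X_0\lrcorner\varphi_0=d\mathbf u\cdot d\mathbf x,\qquad \rho=X_0\lrcorner\psi_0=d\mathbf u\cdot *d\mathbf x-V\,du_{123}.$$
Setting $V=1$ and treating $\theta_0$ as closed gives flat $\mathbb C^3\times S^1$. The complex coordinates are $\mathbf z=\mathbf x+i\mathbf u$, and $\rho=\operatorname{Im}dz_{123}$.

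Take angles $\vartheta_j\in(0,\pi)$ with sum $\pi$, and identify $\mathbb R^6$ with $\mathbb C^3$ by
$$z_j=(e^{i\vartheta_j}u_j+v_j)/\sin\vartheta_j.\tag{2.2}$$
Then $u$ and $v$ are the distances to the special Lagrangian planes $\Pi_0=\mathbb R^3$ and $\Pi_1=\operatorname{diag}(e^{i\vartheta_j})\mathbb R^3$. Superposing the two Taub–NUT metrics gives
$$h_\infty=|d\mathbf z|^2+\frac{|d\mathbf u|^2}u+\varepsilon\frac{|d\mathbf v|^2}v+\Big(1+\frac1u+\frac\varepsilon v\Big)^{-1}\theta^2 .$$

**Theorem 2.2.** *Suppose that $\vartheta_1+\vartheta_2+\vartheta_3=\pi$, with each angle sufficiently close to $\pi/3$. If $q/p$ is sufficiently small, then $\mathscr C$ has an $X$-invariant torsion-free $G_2$ structure whose metric $h$ has holonomy equal to $G_2$ and satisfies the following.*

1. *As $r\to0$, we have $|\nabla^j(h-h^c)|=O(r^{\nu-j})$ for $j\le3$ and some $\nu>0$. Here $h^c$ is a Riemannian cone over $\mathbb{WCP}^3_{p,p,q,q}$ with holonomy $G_2$.*
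2. *As $r\to\infty$, we have $|h-h_\infty|=O(r^{-1/2})$, uniformly up to the fixed loci.*

It follows that $h$ is completed by adding one point, that $X$ has bounded length, and that volume grows like $r^6$. The two fixed loci have transverse types $\mathbb C^2/\mathbb Z_p$ and $\mathbb C^2/\mathbb Z_q$. The limits in Figure 1 hold in the pointed Gromov–Hausdorff sense, and on the right the fixed loci converge to $\Pi_0$ and $\Pi_1$.

From now on, all tensors are circle-invariant. The quaternionic structure of $\mathbb C^4$ induces a map $j$ that changes the signs of $\mathbf u,\mathbf v,\theta_0,\theta_1$. On $\mathscr P$ we let it change the sign of $\mathbf x$ as well, so that $j^*\varphi_0=-\varphi_0$ and $j^*\psi_0=\psi_0$. Every construction on $\mathscr C$ will respect these parities.

## 3. A Hessian equation

The second brane will lie over a 3-manifold on which $\omega$ and $\rho$ both vanish. We take a graph $L=\{\mathbf x=\nabla g(\mathbf u)\}$ and write $S=\operatorname{Hess}g$. The condition becomes
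$$\sigma_2(S)=1+1/u,\tag{3.1}$$
where $\sigma_2$ is the second elementary symmetric function of the eigenvalues. Its linearization is
$$\mathscr Lm=\operatorname{div}(T\nabla m),\qquad T=(\operatorname{tr}S)1-S.$$
Put $A=\operatorname{diag}(\cot\vartheta_j)$, so that $\sigma_2(A)=1$ and $\Pi_1=\{\mathbf x=A\mathbf u\}$.

**Proposition 3.1.** *For $A$ close to $A_0=1/\sqrt3$, equation (3.1) has an even solution on $\mathbb R^3\setminus0$ with $T>0$ and*
$$g=\tfrac{\sqrt2}3u^{3/2}+O(u^{7/4})\ \text{ at }0,\qquad g=\tfrac12\mathbf u\cdot A\mathbf u+O(u)\ \text{ at }\infty.$$
*These expansions can be differentiated. Moreover, an even solution of $\mathscr Lm=0$ is constant if, for all $\delta>0$, it satisfies $dm=O(u^{-3-\delta})$ at $0$ and $dm=O(u^{-11/4+\delta})$ at $\infty$.*

*Proof.* For radial functions, $\sigma_2(S)=u^{-2}(ug'^2)'$. Thus $g_0'=(u^2/3+u/2)^{1/2}$ gives a solution for $A_0$, and its matrix $T$ is positive.

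On spherical harmonics of degree $l$, the operator $\mathscr L$ of $g_0$ has indicial roots $l$ and $-l-1$ at infinity. At the origin they solve $4k^2+2k=3l(l+1)$. For $l=0,1,2$, the latter are
$$\{0,\,-\tfrac12\},\qquad\{1,\,-\tfrac32\},\qquad\tfrac14(-1\pm\sqrt{73})\approx\{1.89,\,-2.39\}.\tag{3.2}$$

Let $b=1$ or $\frac12$. Consider the weighted Hölder space of even functions that are $O(u^{7/4})$ at $0$ and $O(u^b)$ at $\infty$. It is mapped by $\mathscr L$ to the space with weights $u^{-3/4}$ and $u^{b-2}$. Neither $7/4$ nor $b$ is an indicial root for even $l$, so this map is Fredholm [LM]. Its cokernel is dual to the even solutions that are $O(u^{-9/4})$ at $0$ and $O(u^{-1-b})$ at $\infty$.

In either the kernel or the cokernel, a mode with $l\ge2$ tends to zero at both ends, so it vanishes by the maximum principle. A radial mode has zero flux and tends to zero at one end, so it vanishes too. Hence $\mathscr L$ is an isomorphism.

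Now write $g=g_0+\frac12\zeta\,\mathbf u\cdot(A-A_0)\mathbf u+f$, where the cutoff $\zeta$ equals $0$ near the origin and $1$ near infinity. Since $\sigma_2(A)=1$, the implicit function theorem applies with $b=1$. Schauder estimates control the higher derivatives.

The operator of the new solution remains invertible for $b=\frac12$. Given $m$ as in the statement, normalize it to vanish at infinity. Solve $\mathscr Lf=f_0$ for any even test function $f_0$. The boundary terms in Green's formula are $O(u^{1/4-\delta})$ at $0$ and $O(u^{-1/4+\delta})$ at $\infty$. Hence $\int mf_0=0$, and $m=0$. ∎

Put $B=(V+S^2)^{1/2}$ and $B_\infty=(1+A^2)^{1/2}$. The word *homogeneous*, when used near the origin, refers to the dilations of $\mathbb C^4$.

**Lemma 3.2.** *There are coordinates $(y_0,\mathbf v)$ on $\mathscr P\setminus0$ such that $\mathbf x=\nabla g+B\mathbf v$ on a wedge $\mathscr W=\{v\le cu\}$. Near the origin, $\mathbf x$ is homogeneous up to a relative error $O(r^{1/2})$. At infinity, $\mathbf x=A\mathbf u+B_\infty\mathbf v+O(1)$, in agreement with (2.2). At points over $L=\{\mathbf v=0\}$,*
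$$\varphi_0=\varphi[\mathbf e,\theta_0,\mathbf v,V],\qquad\text{where }\mathbf e=-B\,d\mathbf u-S\,d\mathbf v.$$

*Proof.* Set $B_0=(1+1/R)^{1/2}B_\infty$ and
$$\mathbf x=A\mathbf u+\zeta_1(\nabla g-A\mathbf u)+\big(\zeta_2B+(1-\zeta_2)B_0\big)\mathbf v.$$
Here $\zeta_1,\zeta_2$ are cutoff functions of $\log(v/u)$, equal to $1$ for $v\le cu$. The first falls to zero where $v/u$ is large. The second falls to zero very slowly within $v\le u$.

The $\mathbf v$-derivative of $(1+1/R)^{1/2}\mathbf v$ is symmetric, with eigenvalues at least $\frac12(1+1/R)^{1/2}$. The matrix $B_\infty$ is nearly scalar, and $B$ is comparable to $B_0$ for $v\le u$. The terms involving $d\zeta_i$ are small by comparison. So $\partial\mathbf x/\partial\mathbf v$ has uniformly positive symmetric part, and $\mathbf v\mapsto\mathbf x$ is invertible for each $\mathbf u$. The asymptotics follow from Proposition 3.1.

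Along $L$, we have $d\mathbf x=S\,d\mathbf u+B\,d\mathbf v$. Therefore
$$\mathbf e+i\sqrt V\,d\mathbf v=-B^{-1}(S-i\sqrt V)(d\mathbf x+i\sqrt V\,d\mathbf u).$$
The matrix on the right is unitary. By (3.1), its determinant is $\det T/\det B>0$. It thus lies in $SU(3)$, and preserves (2.1). ∎

We use these coordinates to pull forms back from $\mathscr P\setminus0$ to $\mathbb C^4\setminus0$.

## 4. A pair of closed forms

We need six auxiliary forms $\mathbf e,\mathbf f,\lambda,\beta,\gamma,b$ on $\mathscr P\setminus0$. They are independent of $\varepsilon$ and annihilated by $X_0$.

On $\mathscr W$, start with $\mathbf e$ as above and $\mathbf f=*\mathbf e-\frac13V{*d\mathbf v}$. The closed forms $\omega-d(\mathbf v\cdot\mathbf e)$ and $\rho-d(\mathbf v\cdot\mathbf f)$ vanish at points of $L$. Integration along rays in $\mathbf v$ gives primitives that vanish to second order. After adding terms of order $v$ to $\mathbf e$ and $\mathbf f$, we therefore have
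$$d\lambda=\omega,\quad d\beta=\rho,\qquad\text{where }\lambda=\mathbf v\cdot\mathbf e,\quad\beta=\mathbf v\cdot\mathbf f .$$
At infinity, $\mathbf e$ and $\mathbf f$ approach constant forms $\mathbf e_\infty$ and $\mathbf f_\infty$. Extend them beyond $\mathscr W$ by interpolating to these constants for large $r$, and to zero for small $r$.

To extend $\lambda$ and $\beta$ as primitives, begin with the global primitives
$$\mathbf u\cdot d\mathbf x,\qquad\mathbf u\cdot *d\mathbf x-\tfrac13\mathbf u\cdot *d\mathbf u+\tfrac12u^2d\theta_0.$$
Add exact forms, supported at large $r$, so that their leading terms become $\mathbf v\cdot\mathbf e_\infty$ and $\mathbf v\cdot\mathbf f_\infty$. On $\mathscr W$ they differ from $\lambda,\beta$ by closed forms. Integrate these differences radially from the origin, and cut off the resulting primitives with a function of $v/u$. After decreasing $c$, this gives the extensions. All four forms differ from their flat counterparts by a relative error $O(1/r)$.

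The last two forms account for the bending of the first brane by the second. On flat $\mathbb C^3$, let $Y$ be the Hamiltonian vector field of an even function $H$ of degree one, supported in $\{u\le v\}$. The condition
$$d(\Gamma-Y\lrcorner\operatorname{Im}dz_{123})\big|_{\Pi_0}=0$$
is a Poisson equation for $H|_{\Pi_0}$, with an even source of degree $-1$. It can be solved because there is no even harmonic function of degree one.

The pullback of $\Gamma-Y\lrcorner\operatorname{Im}dz_{123}$ to $\Pi_0\setminus0$ is then closed and homogeneous, and so exact. By subtracting a homogeneous exact form supported in $\{u\le v\}$, we obtain a form $\gamma_\infty$ that vanishes at every point of $\Pi_0\setminus0$. Thus $\gamma_\infty=O(u/r)$.

For large $r$, let $\gamma$ be $\gamma_\infty$ cut off to vanish for $u\le1$, and let $b=Y\lrcorner\operatorname{Re}dz_{123}$. For $r\le2$, let $\gamma=\zeta_1\Gamma$ and $b=0$. Interpolate in $r$. Then $\gamma$ vanishes near $u=0$, while $\gamma=\Gamma$ and $b=0$ on $\mathscr W$.

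Define
$$\begin{aligned}
\varphi_\varepsilon&=\varphi_0-\varepsilon\,d(\theta_1\wedge\lambda+\mathbf n\cdot\mathbf e-b),\\
\psi_\varepsilon&=\psi_0-\varepsilon\,d(\theta_1\wedge\beta+\mathbf n\cdot\mathbf f-\theta\wedge\gamma).
\end{aligned}\tag{4.1}$$
On $\mathscr W$, the added terms are $\varepsilon\,d(\boldsymbol\kappa\cdot\mathbf e)$ and $\varepsilon\,d(\boldsymbol\kappa\cdot\mathbf f+\theta\wedge\Gamma)$. By Lemma 2.1, both forms are therefore smooth on $\mathbb C^4\setminus0$. They are closed and annihilated by $\varepsilon X_0-X_1$, so they descend to $\mathscr C$.

Put
$$\ell=\min(r,1),\qquad s=\min(r,\ 1+u,\ \varepsilon\ell+v/\ell).$$
For a tensor $E$, we now write $E=O(t)$ to mean $|\nabla^jE|\le C_j\,t\,s^{-j}$ for all $j$, with constants independent of $\varepsilon$.

Local estimates are made on slices in $\mathbb C^4$, with short orbits unwrapped. The slices are transverse to $X_0$ over $\mathscr W$, and transverse to $X_1$ elsewhere. On each one, we put the corresponding connection $\theta_i$ in radial gauge.

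**Proposition 4.1.** *For small $\varepsilon$, the form $\varphi_\varepsilon$ is positive, and its metric has uniformly bounded geometry at scale $s$ in these charts. The metric equals $h_\infty+O(1/r)$ at infinity, and*
$$E_\varepsilon=\Theta(\varphi_\varepsilon)-\psi_\varepsilon=O\Big(\frac{\varepsilon}{(1+r)(1+u)}\Big).$$

*Proof.* Outside $\mathscr W$, we have
$$\varphi_\varepsilon=\varphi_0+\varepsilon\varphi',\qquad\psi_\varepsilon=\psi_0+\varepsilon\psi'+O\big(\varepsilon^2(1+r)^{-2}\big),$$
with $\varphi',\psi'=O((1+r)^{-1})$. This suffices where $u$ is bounded.

For large $u$, the forms $\varphi',\psi'$ differ by $O(1/ur)$ from their flat counterparts. The latter are sums of two terms. One is the $\varepsilon$-derivative of the pair (2.1) with data $[\mathbf e_\infty,\theta,\mathbf v,1+\varepsilon/v]$. The other is the Lie derivative of the flat pair along $Y$. Both satisfy the flat relation $\Theta'\varphi'=\psi'$. Since $\Theta'$ differs from its flat value by $O(1/u)$, the estimate follows.

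On $\mathscr W$, let $(\hat\varphi,\hat\psi)$ be the pair (2.1) with data $[\mathbf e,\theta,\mathbf v,V+\varepsilon/v]$. It is smooth and non-degenerate across $v=0$. Put
$$\Delta_\varepsilon=(\varphi_\varepsilon-\hat\varphi,\ \psi_\varepsilon-\hat\psi),\qquad\tau=vV,$$
so that $s$ is comparable to $\ell(\tau+\varepsilon)$. The pair $\Delta_0$ vanishes along $L$ by Lemma 3.2, and it is $O(1/r)$ at infinity. Hence $\Delta_0=O(\tau(1+r)^{-2})$, which is small if $c$ is.

By Lemma 2.1, $\Delta_\varepsilon$ is obtained from $\Delta_0$ by replacing $\theta_0$ with $\theta$ and adding
$$\varepsilon\Big(\mathbf n\cdot d\mathbf e,\quad \mathbf n\cdot d\mathbf f-v^{-1}{*d\mathbf v}\cdot(\mathbf f-*\mathbf e)+d\theta_0\wedge\Gamma\Big).$$
The form $*d\mathbf v\cdot(\mathbf f-*\mathbf e)$ vanishes along $L$, so the added term has size $O(\varepsilon(1+r)^{-2})$. This settles the region $\tau\le\varepsilon$, where Lemma 2.1 supplies the derivative bounds.

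For $\tau\ge\varepsilon$, use the coframe $(\mathbf e,V^{-1/2}\theta,V^{1/2}d\mathbf v)$. Then $E_\varepsilon=\mathcal E(\varepsilon/\tau,\Delta_\varepsilon)$ for a universal smooth function $\mathcal E$ with $\mathcal E(\cdot,0)=0$. We also have $\mathcal E(0,\Delta_0)=0$, because $\Theta(\varphi_0)=\psi_0$. Therefore
$$E_\varepsilon=O\big(\varepsilon\tau^{-1}\cdot\tau(1+r)^{-2}\big)+O\big(\varepsilon(1+r)^{-2}\big),$$
as required. The assertions about the metric follow from the same comparisons with $\varphi_0$ and $\hat\varphi$. ∎

We record three consequences of these comparisons.

**(a) The tubes.** Let $\varepsilon\le\delta\ll1$. Divide the region $\{s\le2\delta r\}$ along the branes into pieces of length $\sqrt\delta\,r$. On each piece, $\varphi_\varepsilon$ is within $O(\sqrt\delta)$ of a rescaled copy of $\mathscr P$, up to a finite covering. Under this identification, $s$ is comparable to the function $1+u$ of that copy. For the second brane, this is seen by freezing $V$ and $\mathbf e$ in $\hat\varphi$. The scale factor is then $\varepsilon V^{-1/2}$.

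**(b) The bulk.** Identify invariant forms on $\mathscr C$ and $\mathscr P$ by exchanging $\theta$ and $\theta_0$. As $\varepsilon\to0$, the structure converges away from $L$ to that of $\mathscr P$, and so does the operator $d$. If we simultaneously rescale at radii tending to $0$, the limit is flat $\mathbb R^7$, with $L$ replaced by the graph of $\nabla(\frac{\sqrt2}3u^{3/2})$. At radii tending to $\infty$, the limit is flat $\mathbb C^3\times S^1$ away from $\Pi_0\cup\Pi_1$.

**(c) The vertex.** Replacing each ingredient of (4.1) by its homogeneous leading term gives homogeneous forms $\varphi^c_\varepsilon,\psi^c_\varepsilon$. They differ from $\varphi_\varepsilon,\psi_\varepsilon$ by $O(r^{1/2})$ for $r\le1$. Radial integration from the origin gives a primitive $\Psi=O(r)$ of $\psi_\varepsilon$ there.

## 5. Three-forms on the model spaces

Write $D\alpha=(d\alpha,d^*\alpha)$. On a torsion-free background, a section $\alpha$ of $\Lambda^3_{27}$ defines functionals on 2-forms and 3-forms:
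$$I(\eta)=\int *\alpha\wedge d\eta,\qquad J(\xi)=\int\alpha\wedge d\xi .$$
Both vanish on closed forms. For any vector field $Y$ and function $f$,
$$I(Y\lrcorner\varphi)+J(Y\lrcorner\psi)=0,\qquad J(f\varphi)=0.\tag{5.1}$$
The first identity holds because $d(Y\lrcorner\psi)=\Theta'd(Y\lrcorner\varphi)$, and the second because $\alpha\wedge\varphi=0$.

**Lemma 5.1.** *On flat $\mathbb C^3\times S^1$, every section $\alpha$ of $\Lambda^3_{27}$ with compact support in $\{u>0\}$ satisfies*
$$\|\alpha\|_{L^{8/7}}\le C\|uD\alpha\|_{L^{8/7}}.$$

*Proof.* Let $E$ be a test 3-form. By the Calderón–Zygmund inequality, $E=d\eta+*d\xi$ with $\|\nabla(\eta,\xi)\|_{L^8}\le C\|E\|_{L^8}$. Then $\int\langle\alpha,E\rangle=I(\eta)+J(\xi)$. We shall modify $\eta$ and $\xi$ so that they vanish along $\Pi_0$, keeping both the identity and the bound.

We use the trace theorem [T]. Functions with gradient in $L^8$ restrict onto the homogeneous Besov space $\dot B^{5/8}_{8,8}(\Pi_0)$, with a bounded right inverse. Likewise, the value and normal derivatives of a function with Hessian in $L^8$ can be prescribed in $\dot B^{13/8}_{8,8}$ and $\dot B^{5/8}_{8,8}$. The Riesz transforms are bounded on these spaces.

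Write the pullbacks of $\eta$ and $\xi$ to $\Pi_0\times S^1$ as $\theta\wedge a+\eta_0$ and $\theta\wedge *a'+\xi_0$. By (5.1), we may add pairs $(Y\lrcorner\varphi,Y\lrcorner\psi)$ and $(0,f\varphi)$. A tangential $Y$ removes $\eta_0$, and $f$ removes $\xi_0$. A normal $Y$ adds the same arbitrary 1-form to $a$ and $a'$. Using the Hodge decomposition of $a-a'$, we can thus make $a$ closed and $a'$ coclosed.

Both pullbacks are now exact. The second-order trace theorem provides exact forms that agree with $\eta$ and $\xi$ in all components along $\Pi_0$, and we subtract them.

Since $8>3$, Hardy's inequality now gives $\|(\eta,\xi)/u\|_{L^8}\le C\|E\|_{L^8}$. Integration by parts and duality finish the proof. ∎

Inequalities of this type survive small perturbations of the structure at the relevant scale. Indeed, one can identify the bundles $\Lambda^3_{27}$ by projection and absorb the errors with the interior estimate
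$$\|s\nabla\alpha\|\le C\big(\|sD\alpha\|+\|\alpha\|\big).\tag{5.2}$$

**Lemma 5.2.** *Suppose that $D\alpha=0$ on $\mathscr P$, and that the $L^{8/7}$ norm of $\alpha$ on $\mathscr T\times B_1(\mathbf x)$ is finite and grows at most polynomially in $\mathbf x$. Then $\alpha=0$.*

*Proof.* By interior estimates, the same growth condition holds for the $L^2$ norms of $\alpha$ and its derivatives. The Fourier transform of $\alpha$ in $\mathbf x$ satisfies $(\Delta_{\mathscr T}+|k|^2)\hat\alpha=0$, so it is supported at $k=0$. Thus $\alpha$ is a polynomial in $\mathbf x$. Its leading coefficients are harmonic forms in $L^2(\mathscr T)\cap L^{8/7}(\mathscr T)$.

The only $L^2$ harmonic forms on $\mathscr T$ are the multiples of $d(\theta_0/V)$ [H, HHM]. This form decays exactly like $u^{-2}$, so it is not in $L^{8/7}$. ∎

We shall use the following selection principle twice. Let $m_k,c_k\ge0$ be indexed by $\mathbb Z^n$, with $0<\sum c_k<\infty$ and $\sum m_k\le C\sum c_k$. Then some $k$ satisfies
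$$c_k>0,\qquad m_i\le C'(1+|i-k|)^{n+1}c_k\quad\text{for all }i,\tag{5.3}$$
where $C'$ depends only on $C$ and $n$. To see this, sum $\sum_im_i(1+|i-k|)^{-n-1}$ over $k$ and compare the result with $\sum c_k$.

**Proposition 5.3.** *Compactly supported sections of $\Lambda^3_{27}$ on $\mathscr P$ satisfy*
$$\|\alpha\|_{L^{8/7}}\le C\|(1+u)D\alpha\|_{L^{8/7}}.$$

*Proof.* By Lemma 5.1 and (5.2), the inequality holds if we add to its right-hand side the norm of $\alpha$ on a fixed region $\{u\le M\}$.

Suppose that it fails for a sequence $\alpha_n$ of norm one, with $e_n=\int|(1+u)D\alpha_n|^{8/7}\to0$. Over the unit cube at $k\in\mathbb Z^3$, let $c_k$ be the integral of $|\alpha_n|^{8/7}$ on $\{u\le M\}$. Let $m_k$ be the integral of $|\alpha_n|^{8/7}+e_n^{-1}|(1+u)D\alpha_n|^{8/7}$ over the whole slab.

Apply (5.3), translate $k$ to the origin, and normalize so that $c_0=1$. By (5.2) and Rellich's lemma, a subsequence converges locally to a non-zero form. This limit contradicts Lemma 5.2. ∎

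The next lemma describes the singularities that can occur along a brane. Let $N$ be the circle bundle over $L$.

**Lemma 5.4.** *Let $\alpha$ be a section of $\Lambda^3_{27}$ that is locally integrable near $N\subset\mathscr P\setminus0$, with $D\alpha=0$ off $N$. There is a function $m$ on $L$ such that $\mathscr Lm=0$ and*
$$J(\theta_0\wedge\beta')=\int_Ldm\wedge\beta'\tag{5.4}$$
*for all test 2-forms $\beta'$ on $\mathscr M$ supported near $L$. If $m$ is constant, then $\alpha$ extends smoothly across $N$. The same statements hold in the two flat limits of (b).*

*Proof.* Suppose that a test form $\eta$ vanishes at points of $N$. Cutting it off to a thin tube around $N$ leaves $I(\eta)$ unchanged and keeps $d\eta$ bounded, so $I(\eta)=0$. A form whose pullback to $N$ vanishes differs from such an $\eta$ by an exact form. Hence $I$ depends only on pullbacks to $N$, and so does $J$.

On $N$, the form $\psi_0$ pulls back to zero, and $\varphi_0$ pulls back to a volume form of $L$. Apply (5.1) with $Y$ tangent to $N$. It shows that $I$ and $J$ vanish on forms pulled back from $L$. So
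$$I(\theta_0\wedge a)=\int_Ln\wedge a,\qquad J(\theta_0\wedge\beta')=\int_Lm'\wedge\beta'$$
for distributional forms $n$ and $m'$. These are closed, because $I$ and $J$ vanish on exact forms. Write $m'=dm$.

Now take $Y=\sum Y_i\,\partial/\partial x_i$. Modulo forms on $L$, the pullbacks of $Y\lrcorner\varphi_0$ and $Y\lrcorner\psi_0$ are $\theta_0\wedge Y\cdot d\mathbf u$ and $-\theta_0\wedge TY\cdot *d\mathbf u$. By (5.1), $n=T\nabla m\cdot *d\mathbf u$, and therefore $\mathscr Lm=0$.

If $dm=0$, then $I=J=0$. This means that $D\alpha=0$ weakly across $N$. The proof in the flat limits is identical, and it covers $\Pi_0$ because the two planes are equivalent under $SU(3)$. ∎

## 6. The linearized problem

We return to $(\mathscr C,\varphi_\varepsilon)$, and divide all integrals by the period of $\theta$. The annulus $\mathscr A_k=\{2^k\le r\le2^{k+1}\}$ then has volume comparable to $\ell r^6$. For $0\le\nu\le\frac1{32}$, set
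$$w=\begin{cases}r^{-\nu}&r\le1,\\ r^{5/4}&r\ge1,\end{cases}\qquad W=w\,(\ell r^6)^{-1/8},$$
$$\|E\|_n=\sum_{i\le n}\|Ws^i\nabla^iE\|_{L^8},\qquad\|\alpha\|_*=\|\alpha/W\|_{L^{8/7}}.$$
Fix a cutoff $\zeta$ that falls from $1$ to $0$ on $[1,2]$. For $k<0$, put
$$\Psi_k=d\big(\zeta(2^{-k}r)\big)\wedge\Psi.$$
These 4-forms are $O(1)$. They will compensate for a resonance caused by dilation at the vertex.

**Theorem 6.1.** *For $\varepsilon$ and $\nu$ sufficiently small, every compactly supported $j$-odd section $\alpha$ of $\Lambda^3_{27}$ satisfies*
$$\|\alpha\|_*\le C\Big(\|sD\alpha\|_*+\big\|\big(2^{k\nu}\textstyle\int\alpha\wedge\Psi_k\big)_{k<0}\big\|_{\ell^{8/7}}\Big),$$
*with $C$ independent of $\varepsilon$ and $\nu$.*

*Proof.* It suffices to treat $\nu=0$. We can then apply the result to $\ell^\nu\alpha$ and absorb errors of order $\nu$.

Suppose that $\varepsilon_n\to0$ and $\|\alpha_n\|_*=1$, while the bracket on the right tends to zero. Take a partition of unity adapted to the pieces in (a), and apply Proposition 5.3 on each piece. On $\{s\le\delta r\}$, the cutoffs have gradient $O(\sqrt\delta/s)$. So for a small fixed $\delta$,
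$$\|\alpha\|_*\le C\big(\|sD\alpha\|_*+\|\alpha\|_{*,\{s\ge\delta r\}}\big).$$

Now apply (5.3) to the annuli, as in Proposition 5.3. Here $c_k$ measures $\alpha_n$ on $\mathscr A_k\cap\{s\ge\delta r\}$, and $m_k$ includes both error terms. Rescale at the selected annulus and normalize. A subsequence converges to a non-zero solution of $D\alpha=0$ on one of the three spaces in (b).

The norms of this limit satisfy $\|\alpha\|_{*,\mathscr A_k}\le C(1+|k|)^2$. By Hölder's inequality,
$$\int_{\mathscr A_k}|\alpha|\le Cw\,(1+|k|)^2 .\tag{6.1}$$
Here $w=1$ everywhere on $\mathbb R^7$, and $w=r^{5/4}$ everywhere on $\mathbb C^3\times S^1$. On $\mathscr P$ and $\mathbb R^7$, we also have $\int\alpha\wedge\Psi_k=0$ for $k<0$. These integrals pass to the limit because, again by Hölder's inequality, thin tubes contribute arbitrarily little to them.

We shall show that $\alpha=0$.

*There is no singularity along the branes.* Test (5.4) with forms of unit size on $\mathscr A_k$, and use interior estimates for $\mathscr L$. By (6.1), the oscillation of $m$ there is at most
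$$Cw\,(\ell r^3)^{-1}(1+|k|)^2.$$
Up to logarithms, this is $u^{-2}$ at the vertex and $r^{-7/4}$ at infinity.

On $\mathbb R^7$, the exponent $-2$ applies at both ends, and by (3.2) it is not an indicial root. On $\mathbb C^3\times S^1$, the same is true of $-7/4$. In both cases, separation of variables shows that $m$ is constant. On $\mathscr P$, the function $m$ is even because $\alpha$ is $j$-odd, so Proposition 3.1 applies.

Thus $\alpha$ is smooth away from the origin. On $\mathbb C^3\times S^1$, its components are harmonic functions on $\mathbb R^6\setminus0$ bounded by $r^{-19/4}$ up to logarithms. They therefore vanish, and two cases remain.

*There is no singularity at the origin.* Near the origin, $|\alpha|=O(r^{-7-\delta})$ for every $\delta>0$. Extend $\alpha$ to a distribution with values in $\Lambda^3_{27}$ by subtracting from each test section its value at $0$, times a cutoff.

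The cutoff argument of Lemma 5.4 shows that $I$ and $J$ annihilate test forms that are $O(r^2)$. They also annihilate exact forms. Hence
$$I(\eta)=\langle n,d\eta(0)\rangle,\qquad J(\xi)=\langle n',d\xi(0)\rangle$$
for some $n\in\Lambda^3$ and $n'\in\Lambda^4$.

By adding a delta function to the extension, we arrange that $\pi_{27}n'=0$. The identity $J(f\varphi)=0$ gives $\pi_7n'=0$. In the condition $\int\alpha\wedge\Psi_k=0$, we may replace $\Psi$ by a primitive that is smooth at $0$, since the difference is exact on the punctured ball. As $\alpha\wedge\psi=0$, the condition then reads $J(\zeta\Psi)=0$. This gives $\pi_1n'=0$.

So $J=0$. The value $d(Y\lrcorner\varphi)(0)$ is arbitrary, so (5.1) gives $I=0$ as well. Thus $\alpha$ is smooth at the origin.

On $\mathbb R^7$, the form $\alpha$ is now harmonic and decaying, so it is zero. On $\mathscr P$, its norms on annuli grow at most polynomially, and $\alpha=O(u^{-19/4+\delta})$ where $u\ge1+|\mathbf x|$. Lemma 5.2 shows that it is zero. This is the required contradiction. ∎

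Fix a small $\nu>0$.

**Corollary 6.2.** *Every $j$-even 4-form $E$ with $\|E\|_4<\infty$ can be written as*
$$E=\Theta'd\eta-d\xi-F\psi_\varepsilon-a\wedge\varphi_\varepsilon-\sum_{k<0}c_k\Psi_k,$$
*where $F$ is a function, $a$ is a 1-form, and, uniformly in $\varepsilon$,*
$$\|(\eta,\xi)/s\|_5+\|(F,a)\|_4+\|(2^{-k\nu}c_k)\|_{\ell^8}\le C\|E\|_4 .$$
*The same holds for homogeneous forms on $(\mathscr C,\varphi^c_\varepsilon)$. There the norms are taken on one annulus, and the sum is replaced by one multiple of $d\log R\wedge\Psi^c$.*

Here $s$ is replaced by a comparable smooth function, and $\Psi^c$ is the homogeneous limit of $\Psi$.

*Proof.* Since $E_\varepsilon=O(\varepsilon)$, we may replace $\psi_\varepsilon$ by $*\varphi_\varepsilon$. Then $F$ and $a$ account for the components in $\Lambda^4_1\oplus\Lambda^4_7$. What remains involves the operator
$$P(\eta,\xi)=-\pi_{27}(*d\eta+d\xi),$$
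whose adjoint is $D$ up to signs and Hodge stars. Theorem 6.1 and the Hahn–Banach theorem give the $c_k$, together with a weak solution of
$$Px=E',\qquad E'=\pi_{27}\big(E+\textstyle\sum c_k\Psi_k\big),\qquad\|x/s\|_0\le C\|E\|_0 .$$

To gain regularity, note that $P$ has surjective symbol. Patching local parametrices at scale $s$ gives $PQ=1-K$, where $Q$ has order $-1$ and $K$ is smoothing, with uniform bounds. Let $x_t$ be a mollification of $x$ at scale $ts$, and put $x'=x_t+Q(E'-Px_t)$. Then
$$\|x'/s\|_5\le C_t\|E\|_4,\qquad\|E'-Px'\|_4=\|KP(x-x_t)\|_4\le Ct\|E\|_4 .$$
Fix a small $t$ and iterate. Averaging preserves the symmetries.

For the homogeneous statement, take $\alpha$ with $|\alpha|$ homogeneous of degree $-7$. Cut it off to $n$ consecutive annuli, and apply Theorem 6.1 with $\nu=0$. First move the annuli towards the vertex, using (c), and then let $n\to\infty$. This gives the homogeneous dual estimate, and the rest of the argument is unchanged. ∎

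## 7. Removing the torsion

We first solve a relaxed equation:
$$\Theta(\varphi_\varepsilon+d\eta)=\psi_\varepsilon+d\xi+F\psi_\varepsilon+a\wedge\varphi_\varepsilon+dF_1\wedge\Psi.\tag{7.1}$$
Here $F_1$ is a function of $r$ that vanishes for $r\ge1$.

A ball of radius $s$ has volume at least a constant times $\ell s^6$, and $r/s\le C(1+r)/\varepsilon$. So the rescaled $W^{4,8}$ norm of a tensor $E$ on such a ball is at most
$$C\varepsilon^{-3/4}\,\ell^\nu(1+r)^{-1/2}\,\|E\|_4.\tag{7.2}$$
In dimension seven, $W^{4,8}$ is an algebra that embeds in $C^3$. Hence the nonlinear part of $\Theta$ has Lipschitz constant $O(t)$ for $\|\cdot\|_4$, on forms whose local norms are at most $t\ll1$. Iterating Corollary 6.2 therefore removes any error of norm $O(\varepsilon^{7/8})$ by a correction of comparable norm.

Apply this first to the homogeneous version of (7.1), whose error has norm $O(\varepsilon)$. We obtain a homogeneous solution of norm $O(\varepsilon)$. Multiply it by a cutoff supported in $r\le1$, and substitute it into (7.1) itself.

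On an annulus with $r\le1$, the remaining error has norm $O(\varepsilon)$ when $\nu=0$. By (c), it also has norm $O(r^{1/2})$. It is thus $O(\varepsilon^{7/8}r^{1/16})$. On an annulus with $r\ge1$, Proposition 4.1 bounds the weighted norm by
$$C\varepsilon\,r^{5/4-1-3/8}=C\varepsilon\,r^{-1/8}.$$
Since $\nu<\frac1{16}$, the total norm is $O(\varepsilon^{7/8})$, and a second iteration solves (7.1).

We now have a closed $G_2$ structure $\varphi=\varphi_\varepsilon+d\eta$ with
$$|\varphi-\varphi_\varepsilon|\le C\varepsilon^{1/8}(1+r)^{-1/2}.\tag{7.3}$$
At the vertex, it converges in $C^3$ at rate $r^\nu$ to a homogeneous structure $\varphi^c$. The terms $F$ and $a$ are bounded, and $F_1=O(|\log r|)$.

It remains to show that these extra terms create no torsion. The norms in the next two statements are unweighted $L^2$ norms for $\varphi_\varepsilon$.

**Lemma 7.1.** *Compactly supported invariant functions satisfy $\|f/s\|\le C\|df\|$, with $C$ independent of $\varepsilon$. If $G=\max(M,|\mathbf z|)^{-15/8}$ with $M$ large, then*
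$$\|f\,d\log G\|\le\tfrac{31}{32}\|df\|.$$

*Proof.* The three-dimensional Hardy inequality on the Taub–NUT fibres of the tubes gives $\|f/s\|\le C(\|df\|+\|f/r\|)$. The last term is controlled by the one-dimensional Hardy inequality along rays.

For the second assertion, we use the flat inequality on the exterior of a ball in $\mathbb R^6$:
$$\int\frac{f^2}{|\mathbf z|^2}\le\frac14\int\Big(\frac{\partial f}{\partial|\mathbf z|}\Big)^2 .$$
For $h_\infty$, both $d|\mathbf z|$ and $\partial/\partial|\mathbf z|$ have norm at most $1+O(1/r)$. Our measure is $(1+1/u+\varepsilon/v)(1+O(1/r))$ times the flat one. The excess over the flat measure is at most a fraction $C/s$ of the total. It therefore contributes at most $CM^{-1}\|f/s\|^2$ to the left-hand side. We obtain the constant $\frac{15}{16}+O(1/M)$. ∎

**Proposition 7.2.** *The structure $\varphi$ is torsion-free.*

*Proof.* Put $\tilde F=F-F_1$. Differentiating (7.1) gives
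$$d\Theta(\varphi)=d\tilde F\wedge\psi_\varepsilon+da\wedge\varphi_\varepsilon.$$
Since $\varphi$ is closed, the left-hand side has no $\Lambda^5_7$ component relative to $\varphi$. By (7.3), it follows that
$$\big|\tfrac32d\tilde F+\operatorname{curl}a\big|\le C\varepsilon^{1/8}\big(|d\tilde F|+|da|\big),\qquad\operatorname{curl}a=*(da\wedge *\varphi_\varepsilon).\tag{7.4}$$
Both $G\tilde F$ and $Ga$ lie in $L^2$, because $\frac54+\frac{15}8>3$.

We next put $a$ in Coulomb gauge. By Lemma 7.1, the bilinear form $\int\langle d(G^{-1}f_1),d(Gf_2)\rangle$ is bounded and coercive for the Dirichlet norm. The Lax–Milgram lemma gives a function $f$ such that $a'=a-df$ is coclosed and $Ga'\in L^2$.

Near the vertex, the metric is bi-Lipschitz to a cone and $a$ is bounded. Moser iteration therefore shows that $f$ is bounded there, and Caccioppoli's inequality gives $\int_{\mathscr A_k}|df|^2=O(r^5)$. Consequently, the pair $Z=(\frac32\tilde F,a')$ satisfies $GZ/r\in L^2$.

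Identify spinors with $\Lambda^0\oplus\Lambda^1$. The operator $\mathscr D(f,a)=(d^*a,\,df+\operatorname{curl}a)$ is then the Dirac operator, up to a term linear in the torsion of $\varphi_\varepsilon$. This torsion is $O(\varepsilon/s)$. The Lichnerowicz formula and Lemma 7.1 give
$$\|\nabla Z'\|\le(1+C\varepsilon)\|\mathscr DZ'\|$$
for compactly supported $Z'$.

Take $Z'=\chi GZ$, where $\chi$ is a cutoff. By (7.4), $|\mathscr DZ|\le C\varepsilon^{1/8}|\nabla Z|$. Therefore
$$\|\nabla Z'\|\le(1+C\varepsilon^{1/8})\big(\tfrac{31}{32}\|\nabla Z'\|+\|GZ\,d\chi\|\big).$$
Let $\chi$ exhaust $\mathscr C$, with $|d\chi|\le C/r$. The last term tends to zero, so $Z=0$ by Lemma 7.1. Thus $\tilde F=0$ and $da=0$, which gives $d\Theta(\varphi)=0$. ∎

*Proof of Theorem 2.2.* Let $h$ and $h^c$ be the metrics of $\varphi$ and $\varphi^c$. Both structures are torsion-free, the second as a limit of rescalings of the first. The metrics are therefore Ricci-flat, and smooth in harmonic coordinates. Assertion 2 follows from Proposition 4.1 and (7.3).

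We check that $h^c$ is a Riemannian cone. Let $\varrho$ be the distance from the vertex. Laplacian comparison gives $\operatorname{div}\nabla\varrho^2\le14$ in the weak sense. By homogeneity, $\{\varrho\le t\}$ has volume proportional to $t^7$. Testing against functions of $\varrho$ then forces equality, and Bochner's formula gives $\operatorname{Hess}\varrho^2=2h^c$. The link $\{\varrho=1\}$ meets each dilation orbit once, so it is $\mathbb{WCP}^3_{p,p,q,q}$.

Finally, $\mathscr C$ is simply connected as an orbifold. So the holonomy of either metric is $G_2$ unless that metric has a non-zero parallel vector field [BS]. Such a field for $h$ would give one for $h^c$ in the limit.

On the cone, $\varrho^2$ is strictly convex along each flow line of a parallel field, so the line escapes to infinity in one direction. The norm of the curvature is constant along the line and is $O(\varrho^{-2})$, so the cone would be flat. Its link would then be a finite quotient of $S^6$. This is impossible, because $b_2(\mathbb{WCP}^3_{p,p,q,q})=1$. ∎

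*Remark 7.3.* When all three angles equal $\pi/3$, every choice can be made equivariant under the diagonal action of $SO(3)$ on $(\mathbf u,\mathbf v)$. The quotient of $h$ then has the symmetry exploited in [ABS]. The restriction on the angles entered only in Section 3. The smallness of $q/p$ was used throughout, and removing it would need a different method.
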